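\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,latexsym,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{remark}{{\it Remark}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\dd}{{\rm d}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\ind}{{\rm Index}\,}
\newcommand{\ch}{{\rm ch}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\epf}{$\Diamond$\vspace{0.1in}}

\begin{document}

\title{Finite energy instantons over ALF spaces:\\ asymptotics, index and obstructions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study self-dual connections of finite energy, with any compact structure group, over asymptotically locally flat (ALF) four-manifolds of cyclic or dihedral type. The metric need not satisfy any field equation, and nothing is assumed about holonomy or curvature decay.

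We first show that every such connection approaches an Abelian model at a polynomial rate. Over the multi-Taub--NUT spaces the error is $O(r^{-2})$, which answers a question of Cherkis and Stern. We then compute the virtual dimension of every framed moduli space. The irreducible solutions form a manifold of this dimension over the Schwarzschild and Taub-bolt spaces, and over suitably oriented hyper-K\"ahler ALF spaces.

Two constructions show where the theory stops. There are Ricci flat ALF spaces carrying irreducible instantons of negative virtual dimension. On the quotient of $\R^4$ by an irrational screw motion, where the circle fibration is lost, the energy of an instanton can decay arbitrarily slowly.
\end{abstract}

\centerline{\small{AMS Classification: Primary: 53C07; Secondary: 53C25, 58D27, 58J20}}

\section{Introduction}

An {\it ALF space} is a complete four-manifold whose end is modelled on a circle bundle, with fibers of constant length, over $\R^3$ (cyclic type) or $\R^3/\pm$ (dihedral type). The hyper-K\"ahler examples are $\R^3\times S^1$, the multi-Taub--NUT spaces and the $D_k$ family. The Riemannian Schwarzschild and Taub-bolt spaces are Ricci flat but not K\"ahler. Collapsing the circles at infinity produces a closed manifold $X$, the compactification of Hausel, Hunsicker and Mazzeo \cite{hhm}. An {\it instanton} will be a smooth self-dual connection of finite energy.

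Etesi and Jardim \cite{ej} considered irreducible SU$(2)$ instantons over Ricci flat ALF spaces under two extra hypotheses: a holonomy condition at infinity and rapid decay of the curvature. Their main result \cite[Theorem 3.2]{ej} states that the framed moduli space is empty or a manifold of dimension
\begin{equation}\label{old}
8n-3b^-(X),
\end{equation}
where the integer $n$ is the energy corrected by Chern--Simons terms. Rapid decay excludes all solutions with magnetic charge, among them most of the Schwarzschild instantons of Nagy and Oliveira \cite{no}.

Later work has concentrated on the hyper-K\"ahler case. Assuming generic holonomy at infinity, Cherkis, Larra\'\i n-Hubach and Stern \cite{cls} proved that an instanton over a multi-Taub--NUT space is a sum of Abelian ones up to $O(r^{-2})$, and they computed the index of its Dirac operator. For $\R^3\times S^1$ see also \cite{ns,fr}. Cherkis and Stern \cite{cs} removed genericity from the asymptotic statement on these spaces. Their error term is only $o(r^{-1})$, and they ask whether this loss is real. We know of no index formula, and no asymptotic theorem, that covers arbitrary holonomy over arbitrary ALF metrics.

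The best one could hope for is the theorem of \cite{ej} for every compact group and with finite energy as the only hypothesis. We prove the asymptotic and index-theoretic parts of this statement, without assuming Ricci flatness. We show that the remaining part, the vanishing of obstructions over every Ricci flat ALF space, is false, and we give two sufficient conditions for it.

In Section \ref{two} we attach to each instanton an Abelian model, described by holonomy parameters $\lambda$ and monopole numbers $m$, and derive an energy identity (Theorem \ref{asym}).

In Section \ref{three} we improve the rate of convergence (Theorem \ref{rate}), state the index formula (Theorem \ref{index}) and describe the moduli spaces (Theorem \ref{main}). For SU$(2)$ and a cyclic end the virtual dimension is
\[8n-4m-3\left(b^-(X)-b^1(X)\right).\]

Section \ref{four} contains the examples. Over the multi-Taub--NUT spaces we obtain the error $O(r^{-2})$ for arbitrary holonomy. We also find that (\ref{old}) needs two corrections even under the hypotheses of \cite{ej}: the term $-4m$ cannot be omitted (Theorem \ref{nut}), and obstructions do occur (Theorem \ref{obs}). They do not occur for irreducible instantons over the Schwarzschild and Taub-bolt spaces (Theorem \ref{bolt}). Finally, the term ALF is now often extended to ends modelled on $\R^4$ modulo a screw motion, as for the Kerr metric \cite{bg}. Theorem \ref{screw} shows that on the flat model all instantons have quadratic curvature decay if and only if the screw angle is a rational multiple of $2\pi$.

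The index formula is proved in the Appendix, Section \ref{five}.

\section{The asymptotics and the energy spectrum}\label{two}

Let $\omega$ be the area form of the unit sphere. Let $N_k\to S^2$ be the principal circle bundle with generator $T$ of period $2\pi$ and connection form $\eta$ such that $\dd\eta=\frac k2\omega$. On $(R_0,\infty)\times N_k$, which is a circle bundle over the region $r=|x|>R_0$ of $\R^3$, put
\[g_0=\dd r^2+r^2g_{S^2}+\eta^2,\]
with orientation $\dd r\wedge\omega\wedge\eta$. We write $u=\cO(r^a)$ if $|\nabla^ju|=O(r^{a-j})$ for every $j\geq0$.

\begin{definition}
A complete connected oriented four-manifold $(M,g)$ is an {\rm ALF space of cyclic type} if, outside a compact set, it is $(R_0,\infty)\times N_k$ with $g=g_0+\cO(r^{-\tau})$ for some $0<\tau\leq1$. It is of {\rm dihedral type} if its end is the quotient of such an end by an involution of $N_k$ which covers the antipodal map and reverses $\eta$.
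\end{definition}

\noindent This is the usual quantitative form of the definition in \cite{ej}; up to scale, all the examples considered there satisfy it with $\tau=1$. The cross-section of the end is denoted by $N$. In the dihedral case $T$, $\eta$ and $\omega$ take values in the flat real line bundle $\epsilon$ of the double cover $N_k\to N$.

We often {\it unwrap} the end. This means restricting to the ball of radius $|x|/2$ around $x\in\R^3$, passing to the universal cover, and dividing lengths by $|x|$. The resulting metrics converge smoothly to the Euclidean one as $x\to\infty$.

Let $G$ be a compact Lie group and $P$ a $G$-bundle. A {\it model} is a connection over the end of the form
\begin{equation}\label{model}
\Gamma=\Gamma_\infty+\frac{Q}{2r}\,\eta,\qquad F_{\Gamma_\infty}=-\tfrac12Q\,\omega .
\end{equation}
Here $\Gamma_\infty$ is pulled back from $N$, and $Q$ is a $\Gamma_\infty$-parallel section of $\ad P$ (of $\ad P\otimes\epsilon$ in the dihedral case). Since $r^2\omega+\dd r\wedge\eta$ is self-dual for $g_0$, we have $F^-_\Gamma=\cO(r^{-2-\tau})$.

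The holonomy of $\Gamma_\infty$ around the fibers is parallel and commutes with $Q$. In a unitary representation we diagonalize both over $N_k$. After subtracting a multiple of $\eta$, each joint eigenbundle descends to $S^2$ with constant central curvature. Hence the associated bundle is a sum of line bundles $L(\lambda,m)$, on which $\Gamma$ is
\begin{equation}\label{line}
\nabla_m+i\Big(\lambda+\frac q{2r}\Big)\eta,\qquad q=m-k\lambda .
\end{equation}
Here $\nabla_m$ is pulled back from the homogeneous line bundle of degree $m$ on $S^2$. The pairs $(\lambda,m)$ and $(\lambda+1,m+k)$ are equivalent.

The first lemma is due to \cite{cs} for the multi-Taub--NUT metrics, and we borrow from there the idea of applying the Laplacian to a spectral function of $\nabla_T$. The proof below uses Kato's inequality and only integral bounds on the errors. This is why the metric may be arbitrary.

\begin{lemma}\label{decay}
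The curvature of an instanton $A$ over an ALF end satisfies $F=\cO(r^{-2})$.
\end{lemma}

\pf We may assume that the end is cyclic and that $A$ is a unitary connection on a vector bundle $E$. Uhlenbeck's $\varepsilon$-regularity theorem \cite{uhl,dk} bounds $F$ and all its derivatives at the center of a ball of small energy, and shows that $|F|\to0$ uniformly. The Bochner formula gives, for cut-off functions $\chi$,
\begin{equation}\label{boch}
\int\chi^2|\nabla F|^2\leq C\int\left(|\dd\chi|^2+\chi^2(|F|+|{\rm Rm}|)\right)|F|^2 .
\end{equation}
Let $f_0(x)$ and $f_1(x)$ be the $L^2$ norms of $F$ and $\nabla F$ on the fiber over $x$. Both are square integrable. Put
\[f_2=f_1+r^{-1}f_0,\qquad \rho=f_0^2+r^{-1-\tau}(f_0+f_1),\qquad \cE(R)=\int_{r>R}|F|^2 .\]
Let $\bar g$ be the average of $g$ over the circle action. Since ${\mathcal L}_Tg=\cO(r^{-1-\tau})$, we have $g-\bar g=\cO(r^{-1-\tau})$. Let $\Delta={\rm div\,grad}$ be the Laplacian of the quotient metric of $\bar g$. We identify vector fields on the base with their $\bar g$-horizontal lifts.

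{\it Step 1: the holonomy.} Let $U_t=\exp(t\nabla_T)$ act on sections of $E$. Then $H=U_{2\pi}$ is a unitary endomorphism with $\nabla_TH=0$. For an endomorphism $u$ write $u^t=U_tuU_t^{-1}$. For a vector field $V$ on the base put $F_V=F(V,T)$ and $K_V(t)=\int_0^tF_V^s\,\dd s$. From $[\nabla_V,\nabla_T]=F_V$ we get $U_t\nabla_VU_t^{-1}=\nabla_V-K_V(t)$. Therefore
\begin{equation}\label{hol}
\nabla_VH=K_V(2\pi)H,\qquad \nabla_V(u^t)=(\nabla_Vu)^t+[K_V(t),u^t].
\end{equation}
In particular $|\nabla H|\leq Cf_0$.

Let $V_i$ be an orthonormal frame of the base and $Y=\sum\nabla_{V_i}V_i$. Extend $\Delta$ to endomorphisms as $\sum\nabla_{V_i}\nabla_{V_i}-\nabla_Y$. By (\ref{hol}),
\[\Delta H=\Big(\int_0^{2\pi}J^t\dd t\Big)H+O(f_0^2),\qquad J=\sum\nabla_{V_i}F_{V_i}-F_Y .\]
Up to terms bounded by $C|\nabla T||F|=O(r^{-1-\tau}|F|)$, the section $J$ is the $\bar g$-divergence of $F$ evaluated on $T$. The $g$-divergence of $F$ vanishes, so $|J|\leq Cr^{-1-\tau}(|F|+|\nabla F|)$. Thus $|\Delta H|\leq C\rho$.

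The functions $\tr H^j$ on the base have bounded, square integrable gradients. By the Sobolev inequality on $\R^3$ each differs from a constant by an $L^6$ function, and so converges uniformly at infinity. Hence the spectrum of $H$ converges to a finite set $\{z_a\}$.

For a unit vector $V$, integration along the fiber gives $|F_V^t-F_V|\leq Cf_2$ for $0\leq t\leq2\pi$. Consequently $[H,F_V]=O(f_2)$ and $\nabla_VH=2\pi F_VH+O(f_2)$. If $\psi$ is holomorphic near the $z_a$, Cauchy's formula now gives, for large $r$,
\begin{equation}\label{calc}
\nabla_V\psi(H)=2\pi F_V\,H\psi'(H)+O(f_2).
\end{equation}

{\it Step 2: two inequalities.} Put $S=\prod_a(H-z_a)$, with the $z_a$ distinct. Then $|S|$ is a function on the base which tends to zero, and $|\Delta S|\leq C\rho$. Kato's inequality gives $\Delta|S|\geq-C\rho$. Extend the base metric to $\R^3$. Its Green function is comparable to $|x-y|^{-1}$ \cite{lsw}, so the maximum principle yields
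\[|S|(x)\leq \frac C{|x|}+C\int\frac{\rho(y)}{|x-y|}\,\dd y .\]
By Minkowski's inequality,
\begin{equation}\label{upper}
\int_{r<R}|S|^2\leq CR\,I(R)^2,\qquad I(R)=1+\int\rho\,\min(1,R/r).
\end{equation}

The polynomial defining $S$ has simple roots, and self-duality gives $|F|^2\leq C\sum|F_{V_i}|^2$. So (\ref{calc}) implies $|F|^2\leq C(|\nabla S|^2+f_2^2)$. Insert this into $\Delta|S|^2\geq2|\nabla S|^2-C\rho|S|$ and average over the fiber. For large $r$ we obtain
\[\Delta|S|^2\geq cf_0^2-Cf_1^2-Cr^{-2}|S|^2,\qquad c>0 .\]
Multiply by $\chi^2$, where $\chi$ is supported in $R<r<2R'$ and equals 1 on $2R<r<R'$. Integrate, absorb the $f_1$ term using (\ref{boch}), and let $R'\to\infty$:
\begin{equation}\label{lower}
\cE(2R)\leq CR^{-2}+C\int_{r>R}r^{-2}|S|^2 .
\end{equation}

{\it Step 3: iteration.} Suppose $\cE(R)=O(R^{-a})$ with $0\leq a<1$; this holds for $a=0$. By (\ref{boch}) and the Cauchy--Schwarz inequality, the integral of $r^{-1-\tau}(f_0+f_1)$ over $R<r<2R$ is $O(R^{(1-a)/2-\tau})$. Hence $I(R)^2\leq C(1+R^{1-a-\tau})$. Then (\ref{upper}) and (\ref{lower}) give $\cE(R)=O(R^{-1}+R^{-a-\tau})$. After finitely many steps, $\cE(R)=O(R^{-1})$.

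Now unwrap at $x$. A ball of radius $\sigma$ covers its image at most $C(1+\sigma|x|)$ times, so its energy is at most $C(\sigma+|x|^{-1})$. For a small fixed $\sigma$, $\varepsilon$-regularity finishes the proof. \epf

\noindent Next we obtain a limit, with a rate, from a gradient inequality in the manner of Simon and of \cite{mmr}. The use of Chern--Weil forms of spectral projections follows \cite{cs}.

\begin{lemma}\label{limit}
For every instanton $A$ over an ALF end there are a model $\Gamma$ and an $\varepsilon>0$ such that $A-\Gamma=\cO(r^{-1-\varepsilon})$.
\end{lemma}

\pf We keep the notation above, but now measure with $g_0$. Since $|\nabla H|=O(r^{-2})$, the eigenvalues of $H$ are within $O(r^{-1})$ of the $z_a$. Let $\Phi=\psi(H)$, where $\psi(z)=\frac1{2\pi}\log(z/z_a)$ near $z_a$. By (\ref{calc}) and self-duality,
\begin{equation}\label{bog}
\nabla\Phi=F(\cdot,T)+O(r^{-3}),\qquad F=\nabla\Phi\wedge\eta+*_3\nabla\Phi+O(r^{-2-\tau}).
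\end{equation}
Put $\varphi=r\Phi$, $t=\log r$ and $\sigma=r|\nabla\varphi|+r^{-\tau}$. Both $\varphi$ and $\sigma$ are bounded. Write $F=b\,\omega$ on the horizontal planes of $\{r\}\times N_k$. By (\ref{bog}), $|b+\varphi|\leq C\sigma$.

Integrating over $\{r\}\times N_k$ with the measure $\omega\wedge\eta$, define
\[\Theta(t)=\int\langle\varphi,b\rangle+\tfrac12|\varphi|^2,\qquad y(t)=\int r^2|\nabla\varphi|^2 .\]
The Bianchi identity and (\ref{bog}) give
\[\dd(\langle\varphi,F\rangle\wedge\eta)=\left(\langle\nabla\varphi,\nabla\Phi\rangle+O(r^{-3-\tau})\right){\rm vol}.\]
Since $\nabla\Phi=r^{-1}\nabla\varphi-r^{-2}\varphi\,\dd r$, Stokes' theorem yields
\begin{equation}\label{mono}
\Theta'=y+O({\rm e}^{-\tau t}).
\end{equation}
As $\Theta$ is bounded, $y$ is integrable. Moreover $r\nabla\varphi=r^2F(\cdot,T)+\varphi\,\dd r+O(r^{-1})$, and the norm of the main term is uniformly Lipschitz on the cylinder $\R_t\times N_k$. Hence $\sigma\to0$ uniformly.

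We claim that, for a constant $\Theta_\infty$,
\begin{equation}\label{loj}
\Theta=\Theta_\infty+O(y+{\rm e}^{-\tau t}).
\end{equation}
For $p\in\{r\}\times N_k$ let $u_p(\theta,\vartheta)$, $0\leq\theta\leq\pi$, be the horizontal lift from $p$ of the geodesic of $S^2$ with initial angle $\vartheta$. Trivialize $u_p^*E$ by parallel transport along these curves. The connection becomes $a\,\dd\vartheta$ with $a(0,\vartheta)=0$ and $\partial_\theta a=b\sin\theta+O(r^{-1})$. Thus
\[a(\pi,\vartheta)=-2\varphi(p)+O\Big(\int_0^\pi\sigma(u_p)\,\dd\theta\Big).\]
So the holonomy of the loop $u_p(\pi,\cdot)$ is $\exp(4\pi\varphi(p))+O(\bar\sigma(p))$, where $\bar\sigma(p)=\iint\sigma(u_p)\,\dd\theta\,\dd\vartheta$. But this loop winds $\pm k$ times around the antipodal fiber. Therefore the eigenvalues of $\varphi(p)$ lie within $C\bar\sigma(p)$ of the discrete set
\[\Lambda=\{\mu\in i\R:\ {\rm e}^{4\pi\mu}=z_a^{\pm k}\mbox{ for some }a\}.\]
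The averaging $\sigma\mapsto\bar\sigma$ is bounded on $L^2(N_k)$, because the horizontal geodesic flow preserves volume.

Replace each eigenvalue of $\varphi$ by the nearest point of $\Lambda$. For large $r$ this gives
\[\varphi=\varphi_0+\varphi_1,\qquad\varphi_0=\sum\mu P_\mu,\qquad|\nabla P_\mu|\leq C|\nabla\varphi|,\qquad\int|\varphi_1|^2\leq C\int\sigma^2,\]
where the $P_\mu$ are projections of constant rank. The Chern--Weil form $c_\mu=\tr(P_\mu F+P_\mu\nabla P_\mu\wedge\nabla P_\mu)$ is closed and $O(r^{-2})$. Hence $\dd(c_\mu\wedge\eta)=O(r^{-4})$, and $\int c_\mu\wedge\eta$ is constant up to $O(r^{-1})$. So $\int\langle\varphi_0,b\rangle$ is constant up to $O(y+r^{-1})$. Now (\ref{loj}) follows from the identity
\[\Theta=\int\langle\varphi_0,b\rangle+\tfrac12|\varphi_0|^2+\langle\varphi_1,b+\varphi\rangle-\tfrac12|\varphi_1|^2 .\]

Put $w=\Theta_\infty-\Theta+C_1{\rm e}^{-\tau t}$ with $C_1$ large. By (\ref{mono}), $w$ decreases to zero and $w'\leq-y-{\rm e}^{-\tau t}$. By (\ref{loj}), $w\leq-Cw'$. Hence $w$, and with it $\int_t^\infty y$, decays exponentially. Equivalently, $\sigma$ has $L^2$ norm $O(r^{-c})$ on unwrapped balls, for some $c>0$.

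Let $\Xi=-2r^2F(\partial_r,T)=\cO(1)$. By (\ref{bog}), $\Xi=2\varphi+O(\sigma)$ and
\[\Omega:=F+\tfrac12\Xi\,(\omega+r^{-2}\dd r\wedge\eta)=O(r^{-2}\sigma).\]
On unwrapped balls, $\Omega$ is therefore $O(r^{-c})$ in $L^2$, and $\nabla\Xi=2\nabla\varphi+\nabla(\Xi-2\varphi)$ is $O(r^{-c})$ in $L^2_{-1}$. All their derivatives are bounded there by Lemma \ref{decay}. Interpolation gives $\Omega=\cO(r^{-2-\varepsilon})$ and $\nabla\Xi=\cO(r^{-1-\varepsilon})$ for a small $\varepsilon>0$.

Consider the $G$-connection $A'=A-\Xi\eta/2r$, which is also well defined over a dihedral end. Its curvature is $-\frac12\Xi\,\omega+\cO(r^{-2-\varepsilon})$, so in the radial gauge $\partial_rA'=\cO(r^{-2-\varepsilon})$. Such estimates can be tested with $r\partial_r$, $rT$ and the horizontal lifts of vector fields on $S^2$. Integrating from infinity, with induction on the number of derivatives, we get $A'=\Gamma_\infty+\cO(r^{-1-\varepsilon})$ and $\Xi=Q+\cO(r^{-\varepsilon})$. In the limit $Q$ is parallel and $F_{\Gamma_\infty}=-\frac12Q\omega$. \epf

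\noindent For a bundle $E$ associated with a unitary representation, the energy is
\[e(E)=\int_M\ch_2(E,A)=\frac1{8\pi^2}\int_M|F|^2,\qquad|\xi|^2=-\tr\xi^2 .\]
We shall use two facts about such integrals. First, for connections with curvature $\cO(r^{-2})$ they do not change when a term $\cO(r^{-1})$ is added, because the transgression form is $O(r^{-3})$. Second, for the connection $\nabla_m+i\ell(r)\eta$ a direct computation gives
\begin{equation}\label{ch}
\int_{[r_1,r_2]\times N_k}\ch_2=-\int_{\ell(r_1)}^{\ell(r_2)}(m-k\ell)\,\dd\ell .
\end{equation}
Suppose that $E=\bigoplus L(\lambda_a,m_a)$ over a cyclic end. Deforming each $\ell$ from $\lambda_a$ to $0$ extends $E$ to a bundle $\bar E$ over $X$, and (\ref{ch}) measures the change in the integral. We have proved the following.

\begin{theorem}\label{asym}
Let $(M,g)$ be any ALF space and $G$ any compact Lie group. Every $G$-instanton $A$ satisfies $F_A=\cO(r^{-2})$ and $A=\Gamma+\cO(r^{-1-\varepsilon})$ for some model $\Gamma$ and some $\varepsilon>0$. If the end is cyclic, then in every unitary representation
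\[e(E)=\int_X\ch_2(\bar E)-\sum_a\Big(m_a\lambda_a-\frac k2\lambda_a^2\Big).\quad\Diamond\]
\end{theorem}

\begin{remark}\rm
For SU$(2)$ and a cyclic end, the fundamental bundle is $L(\lambda,m)\oplus L(-\lambda,-m)$ near infinity. We normalize so that $0\leq\lambda\leq\frac12$, with $q\geq0$ if $\lambda=0$ and $q\leq0$ if $\lambda=\frac12$. The energy $e$ then determines an integer
\begin{equation}\label{n}
n=e+2m\lambda-k\lambda^2 .
\end{equation}
The rapid decay condition of \cite{ej} is $\cE(R)=o(R^{-1})$. It holds exactly when $q=0$. In that case $\Gamma$ is flat, so the weak holonomy condition of \cite{ej} holds too whenever $N$ is not simply connected or $\Gamma$ is trivial. Note that $m=k\lambda$ need not vanish.
\end{remark}

\section{The moduli space}\label{three}

Fix a $G$-bundle $P$ over $M$ and a connection $\Gamma$ which is a model near infinity. Extend $r$ to a positive function on $M$, and define the space $W^j_\delta$ by the norm
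\[\sum_{i\leq j}\Vert r^{i-\delta-3/2}\nabla^i_\Gamma u\Vert_{L^2}.\]
Unwrapping turns these into ordinary Sobolev norms on four dimensional balls, so the usual elliptic estimates hold. Also $W^1_\delta\cdot W^1_{\delta'}\subset W^0_{\delta+\delta'}$, and $W^j_\delta\cdot W^j_{\delta'}\subset W^j_{\delta+\delta'}$ for $j\geq3$. Elements of $W^3_\delta$ are $O(r^\delta)$, and a section which is $\cO(r^\delta)$ lies in $W^j_{\delta'}$ for all $\delta'>\delta$.

The deformation operator is $D_A=\dd_A^*\oplus\sqrt2\,\dd_A^-$, acting on $\Omega^1(\ad P)$.

\begin{lemma}\label{fred}
Let $A\in\Gamma+W^3_{\delta_0}$ with $\delta_0<-1$.
\begin{itemize}
\item[(i)] For $-2<\delta<-\frac12$ the operator $D_A:W^1_\delta\to W^0_{\delta-1}$ is Fredholm, with kernel and cokernel independent of $\delta$. If $u\in W^1_\delta$ and $D_Au\in W^0_{\delta'-1}$ with $\delta'$ in the same interval, then $u\in W^1_{\delta'}$.
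\item[(ii)] For $-1<\delta<0$ the operator $\dd_A^*\dd_A:W^2_\delta\to W^0_{\delta-2}$ is invertible on sections of $\ad P$.
\end{itemize}
\end{lemma}

\pf (i) The estimates near infinity may be proved on a cyclic end. The horizontal lifts $e_1,e_2,e_3$ of the coordinate fields, together with $T$, form a $g_0$-orthonormal frame which is parallel up to $\cO(r^{-2})$. It trivializes the spinor bundles $S^\pm$. Now $D_A$ is the Dirac operator coupled to $S^-\otimes\ad P$ \cite{ahs}. So, up to an operator $O(r^{-\varepsilon})\nabla+O(r^{-1-\varepsilon})$, each summand $L(\lambda,m)$ of $\ad P\otimes\C$ contributes two copies of
\[\cD_c=\sum_{i=1}^3\sigma_i\nabla_{e_i}+\nabla_T,\qquad\nabla=\nabla_m+i\Big(\lambda+\frac c{2r}\Big)\eta,\]
with $c=q$. The $\sigma_i$ are constant Clifford matrices. We keep $c$ free for use in the Appendix. Decompose into Fourier modes $l\in\Z$ along the fibers.

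Call a mode {\it massive} if $\lambda+l\neq0$. Let $u$ be a sum of massive modes supported at large $r$. Then $\Vert u\Vert\leq C\Vert\nabla_Tu\Vert$ in $L^2$, and the Weitzenb\"ock formula gives
\begin{equation}\label{massive}
\Vert u\Vert+\Vert\nabla u\Vert\leq C\Vert\cD_cu\Vert .
\end{equation}
This estimate survives the addition of any term $O(r^{-1})$ of order zero. It therefore holds with any weight whose logarithmic derivative is $O(r^{-1})$, including truncated powers of $r$.

For the remaining mode we may take $\lambda=l=0$, so that $q=m$. In polar coordinates on $\R^3$,
\[\cD_c=\sigma_r\Big(\partial_r+\frac{1+B_c}r\Big),\qquad B_c=B+\frac c2\gamma .\]
Here $B$ is the Dirac operator of $S^2$ twisted by $\nabla_q$, and $\gamma$ is the chirality, which anticommutes with $B$. The non-zero eigenvalues of $B$ are $\pm\sqrt{j(j+|q|)}$ for $j\geq1$. Its kernel has dimension $|q|$ and a single chirality. So $B_c$ has the eigenvalues $\pm\sqrt{j(j+|q|)+c^2/4}$ and, if $q\neq0$, one further eigenvalue $\mu_0=\pm c/2$. An eigenvalue $\mu$ gives a homogeneous solution of degree $-1-\mu$. Call these degrees {\it critical}.

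If $\delta$ is not critical, then (\ref{massive}) and the Fourier transform in $\log r$ give $\Vert u\Vert_{W^1_\delta}\leq C\Vert\cD_cu\Vert_{W^0_{\delta-1}}$ for $u$ supported at large $r$. The same holds for the adjoint at the dual weight $-2-\delta$. These estimates are stable under the perturbation above and imply the Fredholm property. Separation of variables, with (\ref{massive}) for the massive modes, also gives:
\begin{itemize}
\item[($*$)] If $u\in W^1_\delta$ and $\cD_cu\in W^0_{\delta'-1}$, with $\delta'<\delta$ both non-critical, then near infinity $u$ is the sum of an element of $W^1_{\delta'}$ and of homogeneous solutions with degrees in $(\delta',\delta)$.
\end{itemize}
Apply ($*$) and its analogue for the adjoint in steps of size $\varepsilon$. This proves (i), provided that no critical degree lies in $(-2,-\frac12)$ when $c=q$.

For $c=q$ the eigenvalues are $\pm(j+|q|/2)$ and $\mu_0$, so it suffices to show that $\mu_0=-|q|/2$. Otherwise the adjoint, in which $c$ changes sign, has a solution of degree $\nu=-1+|q|/2$. The Dirac monopole is self-dual, so $\cD_q\cD_q^*=\nabla^*\nabla+q^2/4r^2$ on $\R^3\setminus\{0\}$. This forces $\nu(\nu+1)\geq q^2/4$, which is false.

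(ii) For $u$ supported at large $r$, the inequalities of Hardy and Kato give $\Vert u/r\Vert\leq(2+o(1))\Vert\nabla u\Vert$. Put $\beta=-\delta-\frac12$, so that $|\beta|<\frac12$. Then
\[\int r^{2\beta}\langle\dd_A^*\dd_Au,u\rangle=\Vert\nabla(r^\beta u)\Vert^2-\Vert u\,\dd(r^\beta)\Vert^2\geq C^{-1}\Vert u\Vert^2_{W^1_\delta}.\]
The dual weight $-1-\delta$ lies in the same interval, so the operator is Fredholm. Its kernel and cokernel consist of decaying harmonic sections, and these vanish by the maximum principle. \epf

\noindent For $-2<\delta<-1$ and $j\geq3$, let ${\mathcal G}$ be the group of gauge transformations in $1+W^{j+1}_{\delta+1}$. It acts freely on $\Gamma+W^j_\delta$. Part (ii) and the implicit function theorem provide Coulomb slices, exactly as in \cite[Section 4.2]{dk}. A first consequence is an improved rate.

\begin{theorem}\label{rate}
In Theorem \ref{asym} the model can be chosen so that $A-\Gamma=\cO(r^\delta)$ for every $\delta>-1-\tau$. If a connection $\Gamma'=\Gamma+\cO(r^{-1-\tau})$ is exactly self-dual near infinity, then $A=\Gamma'+\cO(r^{-2})$ in a suitable gauge.
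\end{theorem}

\pf Cut off $a=A-\Gamma$ so that it is supported in $r>R$. For large $R$ it is small in $W^3_{-1-\varepsilon/2}$, so it can be put in Coulomb gauge relative to $\Gamma$. Near infinity we then have
\[\dd_\Gamma^*a=0,\qquad\dd_\Gamma^-a=-F_\Gamma^--(a\wedge a)^- .\]
If $a\in W^3_\delta$ with $-1-\tau<\delta<-1$, then Lemma \ref{fred} and elliptic estimates give $a\in W^j_{\delta'}$ for all $j$ and all $\delta'>\max(2\delta+1,-1-\tau)$. Iteration proves the first claim, since a gauge transform of a model is a model.

With $\Gamma'$ in place of $\Gamma$ the source term is absent, and we obtain $a=\cO(r^\delta)$ for all $\delta>-2$. The operators $\cD_q$ then map $a$ into $W^j_{\delta'-1}$ for some $\delta'$ slightly below $-2$. By ($*$), $a$ is a homogeneous solution of degree $-2$ plus $\cO(r^{\delta'})$. \epf

\noindent Fix $j\geq3$ and $-1-\tau<\delta<-1$, and define the {\it framed moduli space}
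\[\cM(P,\Gamma)=\{A\in\Gamma+W^j_\delta:\ F_A^-=0\}/{\mathcal G}.\]
Its elements all have the same finite energy. By Theorem \ref{rate}, every instanton occurs in one of these spaces.

Let $d=\dim G$ and $e_\ad=e(\ad P\otimes\C)$. Over $N_k$, split $\ad P\otimes\C$ into $d$ line bundles (\ref{line}), with the normalization
\begin{equation}\label{norm}
0\leq\lambda_a\leq1,\qquad q_a\geq0\mbox{ if }\lambda_a=0,\qquad q_a\leq0\mbox{ if }\lambda_a=1 .
\end{equation}
Put
\[\beta(\Gamma)=\sum_{a=1}^d\big((2\lambda_a-1)q_a-k\lambda_a(1-\lambda_a)\big).\]
For $\lambda_a\notin\Z$ the summand is twice the boundary term of \cite[Theorem D]{cls}. In the dihedral case, let $n_+$ and $n_-$ be the dimensions of the spaces of $\Gamma_\infty$-parallel sections of $\ad P$ and $\ad P\otimes\epsilon$ over $N$. The next result is proved in the Appendix.

\begin{theorem}\label{index}
Let $[A]\in\cM(P,\Gamma)$. If the end is cyclic, then
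\[\ind D_A=2e_\ad+\beta(\Gamma)-d\left(b^-(X)-b^1(X)\right).\]
If the end is dihedral, then
\[\ind D_A=2e_\ad+\tfrac12\beta(\Gamma)-d\left(b^-(X)-b^1(X)\right)-\tfrac12(d-n_++n_-).\]
\end{theorem}

\noindent Since $\dd_A^-\dd_A=0$, Lemma \ref{fred}(ii) shows that $D_A$ and $\dd_A^-$ have the same cokernel. By Lemma \ref{fred}(i) and duality, this is the {\it obstruction space}
\[H^-_A=\{\psi\in\Omega^-(\ad P):\ \dd_A\psi=0,\ \psi=\cO(r^\nu)\mbox{ for all }\nu>-\tfrac32\}.\]
We call $A$ {\it irreducible} if $\ad P$ has no non-zero parallel section. The following criteria adapt those of \cite{ahs} and \cite{ito} for closed manifolds.

\begin{lemma}\label{vanish}
The space $H^-_A$ vanishes in each of the following cases:
\begin{itemize}
\item[(i)] $\frac13{\rm Scal}_g-2W_g^-\geq0$ on $\Lambda^-$;
\item[(ii)] $A$ is irreducible, and for some function $f$ with $C^{-1}\leq rf\leq C$ the metric $\tilde g=f^2g$ is K\"ahler, with anti-self-dual K\"ahler form and positive scalar curvature.
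\end{itemize}
\end{lemma}

\pf Let $\psi\in H^-_A$. Since $F_A^-=0$, the Weitzenb\"ock formula reads
\[\nabla^*\nabla\psi+(\tfrac13{\rm Scal}-2W^-)\psi=0\]
in every metric conformal to $g$. In case (i), $|\psi|$ is subharmonic and tends to zero, so $\psi=0$.

In case (ii) use $\tilde g$, which is complete. The curvature term vanishes on the K\"ahler form $\tilde\omega$ and equals $\frac12{\rm Scal}_{\tilde g}$ on its orthogonal complement. So $|\psi|_{\tilde g}=f^{-2}|\psi|_g=O(r^{3/5})$ is subharmonic. It lies in $L^{3/2}(M,\tilde g)$, since $\int^\infty r^{9/10-4+2}\dd r<\infty$. On a complete manifold a non-negative subharmonic function in $L^p$, $p>1$, is constant \cite{yau}. Hence $\psi$ is parallel and equals $\tilde\omega\otimes\xi$ with $\nabla_A\xi=0$. Irreducibility gives $\xi=0$. \epf

\noindent On a Coulomb slice the map $A\mapsto F_A^-\in W^{j-1}_{\delta-1}$ is smooth and Fredholm. The Kuranishi construction \cite[Section 4.2]{dk} therefore gives our main result.

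\begin{theorem}\label{main}
Let $(M,g)$ be any ALF space and $G$ any compact Lie group. Every $G$-instanton belongs to some $\cM(P,\Gamma)$. Near $[A]$ this space is the zero set of a smooth map from an open set in the $L^2$ kernel of $D_A$ to $H^-_A$. Its virtual dimension is given by Theorem \ref{index}.

If $g$ satisfies Lemma \ref{vanish}(i), then $\cM(P,\Gamma)$ is empty or a smooth manifold of that dimension. If $g$ is as in Lemma \ref{vanish}(ii), the same holds for its irreducible part.

For $G={\rm SU}(2)$ and a cyclic end, with $n$ and $m$ as in (\ref{n}), the virtual dimension is
\[8n-4m-3\left(b^-(X)-b^1(X)\right).\]
\end{theorem}

\pf Only the last formula remains. We have $e_\ad=4e$, and the pairs $(\lambda_a,q_a)$ are $(0,0)$, $(2\lambda,2q)$ and $(1-2\lambda,-2q)$. Hence
\[2e_\ad+\beta(\Gamma)=8e+4q(4\lambda-1)-4k\lambda(1-2\lambda)=8n-4m .\quad\Diamond\]

\section{Case studies}\label{four}

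\centerline{\sc The hyper-K\"ahler spaces}
\vspace{0.15in}

\noindent Orient a hyper-K\"ahler ALF space so that its K\"ahler forms are anti-self-dual. Then ${\rm Scal}=0$ and $W^-=0$, so every $\cM(P,\Gamma)$ is smooth. This includes the $D_k$ family.

The multi-Taub--NUT space $M_s$ with centers $p_1,\dots,p_s$ has the metric
\[V\dd x^2+V^{-1}\eta_V^2,\qquad V=1+\sum_{i=1}^s\frac1{2|x-p_i|},\qquad\dd\eta_V=-*_3\dd V .\]
We may take $\eta_V=\eta+\cO(r^{-2})$, and $M_0=\R^3\times S^1$. In the present orientation $k=s$, $b^+(X)=s$ and $b^-(X)=b^1(X)=0$ \cite{hhm}. For a harmonic function $u$ on the base, the form
\begin{equation}\label{ab}
\dd(uV^{-1}\eta_V)+*_3\dd u
\end{equation}
is closed and self-dual. The choices $u=1/(2|x-p_i|)$ extend smoothly and give a basis of the $L^2$ harmonic 2-forms.

\begin{theorem}\label{nut}
Every unitary instanton over $M_s$, $s\geq0$, is near infinity a sum of Abelian instantons plus $\cO(r^{-2})$.

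For $s\geq3$ there are irreducible, rapidly decaying ${\rm SU}(2)$ instantons over $M_s$ of energy $1-1/s$, asymptotic to a flat connection, whose framed moduli space has dimension $4$.
\end{theorem}

\pf By (\ref{ab}) with $u=\lambda+m/2r$, the connection $\nabla_m+iuV^{-1}\eta_V$ is self-dual. It differs from (\ref{line}) by $\cO(r^{-2})$, so Theorem \ref{rate} gives the first claim.

Now place the origin at $p_1$ and take $m=1$, $\lambda=1/s$. This connection extends smoothly to a line bundle $L$ over $M_s$, and it has $q=0$. Let $A_0$ be the induced connection on $L\oplus L^{-1}$. The Euclidean identity $\Delta(u^2/V)=2V|\dd(u/V)|^2$ and the divergence theorem give
\[e=\frac1\pi\int_{\R^3}V|\dd(u/V)|^2=1-2\lambda+s\lambda^2=1-\frac1s .\]
So $n=m=1$, and $[A_0]$ lies in a smooth moduli space of dimension 4.

Since $0<\lambda<\frac12$, the stabilizer of $\Gamma_\infty$ is a circle. It extends to the stabilizer of $A_0$ and acts on the moduli space. If $A$ is reducible, a parallel section of $\ad P$ converges along rays to a generator of this circle, so $[A]$ is a fixed point. The invariant part of the tangent space at $[A_0]$ consists of ordinary $L^2$ harmonic 1-forms, and these vanish because $b^1(X)=0$. Hence $[A_0]$ is an isolated fixed point, and all nearby points are irreducible. \epf

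\begin{remark}\rm
The first claim settles the question raised in the introduction of \cite{cs}. The second contradicts the divisibility by 8 in \cite[Theorem 4.2]{ej} and the integrality of the energy asserted in \cite{ete}. The existence of such solutions should also be accessible through the bow construction \cite{che}.
\end{remark}

\vspace{0.15in}
\centerline{\sc The multi-Taub--NUT spaces with the complex orientation}
\vspace{0.15in}

\noindent Now reverse the orientation, so that $b^+(X)=0$ and $b^-(X)=s$. We use the gluing construction of Taubes \cite{tau}, in the form of \cite[Section 7.2]{dk} and with a finite symmetry group (cf. \cite{bks}). The group is chosen so that the obstruction space has no invariant vectors.

\begin{theorem}\label{obs}
If the centers are collinear, then $M_s$ with the complex orientation carries an irreducible, rapidly decaying ${\rm SU}(2)$ instanton of energy $4$ which is asymptotic to the trivial connection. Its virtual dimension is $32-3s$, which is negative for $s\geq11$.
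\end{theorem}

\pf A two-torus acts effectively on $M_s$ by isometries and fixes the $L^2$ harmonic forms (\ref{ab}). Identify its subgroup $K=\Z_2\times\Z_2$ with $Q_8/\pm1$, where $Q_8\subset{\rm SU}(2)$ is the quaternion group. Let $Q_8$ act on $M_s\times\C^2$ through both factors.

The obstruction space of the trivial connection is the space of $L^2$ anti-self-dual harmonic forms tensored with ${\mathfrak{su}}(2)$; see the beginning of the Appendix. It has no invariant vectors, because ${\mathfrak{su}}(2)$ has none. So on invariant forms $\dd^-$ has a bounded right inverse $P_0:W^0_{-5/2}\to W^1_{-3/2}$.

Give 2-forms the norm $\Vert r\xi\Vert_{L^2}$ of $W^0_{-5/2}$, and 1-forms the norm $\Vert r^{1/2}a\Vert_{L^4}$. Then $P_0$ and the wedge product are bounded.

Choose a point with a free $K$-orbit and normal coordinates $y$ around it. Let $I_t$ be the basic instanton of scale $t$ on $\R^4$, in the gauge where $|I_t|\leq Ct^2|y|^{-3}$. Cut it off to the trivial connection on $t^{1/2}<|y|<2t^{1/2}$, and copy the result to the other three points of the orbit by $Q_8$. This gives an invariant connection $A_t$ with $\int\ch_2=4$ and $\Vert F^-_{A_t}\Vert\to0$ as $t\to0$.

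The basic instanton on $S^4$ is unobstructed. So $\dd^-_{I_t}$ has a right inverse $P_1$ with
\[\Vert P_1\xi\Vert_{L^4}+\Vert\dd_{I_t}P_1\xi\Vert_{L^2}\leq C\Vert\xi\Vert_{L^2},\]
uniformly in $t$ by conformal invariance. Let $\chi_0$ rise from 0 to 1 on $t^{3/4}<|y|<t^{1/2}$, and let $\chi_1$ fall from 1 to 0 on $t^{1/2}<|y|<t^{1/4}$, both linearly in $\log|y|$. Then $\Vert\dd\chi_i\Vert_{L^4}\to0$.

Split an invariant form as $\xi=\xi_0+\xi_1$, where $\xi_1$ is its restriction to the four balls $|y|<t^{1/2}$. Put $\tilde P\xi=\chi_0P_0\xi_0+\chi_1P_1\xi_1$, with the second term defined equivariantly on the four balls. The error $\dd^-_{A_t}\tilde P\xi-\xi$ has three sources:
\begin{itemize}
\item[(i)] the forms $\dd\chi_i$;
\item[(ii)] the connection forms $A_t$ and $I_t$ on $|y|>t^{3/4}$, whose $L^4$ norms are $O(t^{1/2})$;
\item[(iii)] the deviation of the metric from the Euclidean one on $|y|<t^{1/4}$, which is $O(t^{1/2})$.
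\end{itemize}
By H\"older's inequality the error is $o(1)\Vert\xi\Vert$. So $\dd^-_{A_t}$ has a uniformly bounded right inverse $P_t$ on invariant forms.

For small $t$ the contraction principle solves $\xi+(P_t\xi\wedge P_t\xi)^-=-F^-_{A_t}$. Then $a=P_t\xi$ lies in $W^1_{-3/2}$ and $A=A_t+a$ is self-dual. Being locally in $L^2_1$, it is gauge equivalent to a smooth connection \cite[Section 4.4]{dk}. Approximating $a$ by compactly supported forms shows that its energy is 4.

Since $rF_A\in L^2$, we have $q=0$. The holonomy around almost every distant fiber differs from 1 by at most $C\int|a|$, taken over that fiber, and $a\in L^2$. So $\lambda=m=0$ and $n=4$. If $A$ were reducible, its curvature would give a non-zero self-dual $L^2$ harmonic form, contrary to $b^+(X)=0$. \epf

\begin{remark}\rm
These instantons satisfy all the hypotheses of \cite[Theorem 3.2]{ej}, and $\dim H^-_A\geq3s-32$. So that theorem, and the vanishing result \cite[Lemma 3.4]{ej} on which it rests, do not hold as stated.
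\end{remark}

\vspace{0.15in}
\centerline{\sc The Schwarzschild and Taub-bolt spaces}
\vspace{0.15in}

\noindent Consider the Ricci flat metrics
\[g=(\rho^2-\nu^2)\Big(\frac{\dd\rho^2}{U}+g_{S^2}\Big)+\frac U{\rho^2-\nu^2}\,\zeta^2,\qquad U=\rho^2-2\mu\rho+\nu^2,\]
where $\zeta$ is a multiple of a connection form and $\dd\zeta=2\nu\omega$. The Schwarzschild space has $\mu>\nu=0$, the Taub-bolt space has $\mu=\frac54\nu>0$, and the Taub--NUT space has $\mu=\nu>0$.

\begin{theorem}\label{bolt}
Let $M$ be the Schwarzschild or the Taub-bolt space with either orientation, or the Taub--NUT space with the complex orientation. Then every irreducible instanton is unobstructed. For ${\rm SU}(2)$ the irreducible part of each framed moduli space is empty or a manifold of dimension $8n-4m-3$.
\end{theorem}

\pf The metrics $(\rho\mp\nu)^{-2}g$ are K\"ahler (cf. \cite{bg}), with K\"ahler forms
\[(\rho\mp\nu)^{-2}\left((\rho^2-\nu^2)\,\omega\mp\dd\rho\wedge\zeta\right)\]
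of opposite duality. By the conformal change formula, their scalar curvatures are $12(\mu\mp\nu)/(\rho\mp\nu)$. Both are positive in the Schwarzschild and Taub-bolt cases. For Taub--NUT the lower sign gives positive scalar curvature, and its K\"ahler form has duality opposite to the hyper-K\"ahler forms. So Lemma \ref{vanish}(ii) applies. The compactifications are $S^2\times S^2$, $\C P^2\#\overline{\C P}^2$ and $\overline{\C P}^2$, and each has $b^1=0$ and $b^-=1$. \epf

\noindent Over the Schwarzschild space rapid decay means $m=0$, and we recover the dimension $8e-3$ stated in \cite{ej}.

\vspace{0.25in}
\centerline{\sc Flat space modulo a screw motion}
\vspace{0.15in}

\noindent Let $Y_\theta$ be the quotient of $\R^3\times\R$ by $(x,t)\mapsto(R_\theta x,t+2\pi)$, where $R_\theta$ is the rotation by $\theta$ around the $x_3$-axis. Put $r=|x|$. We need a uniform version of the existence argument of Taubes \cite{tau}. Write $\Vert\cdot\Vert_*$ for the sum of the $L^1$ and $L^\infty$ norms.

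\begin{lemma}\label{taubes}
There is an $\varepsilon_0>0$ with the following property. If a smooth ${\rm SU}(2)$ connection $A$ over $Y_\theta$ has $|F_A|\leq1$ and $\Vert F^-_A\Vert_*\leq\varepsilon_0$, then $A+a$ is self-dual for some smooth $a$ with $\Vert a\Vert_{L^2}+\Vert a\Vert_{L^\infty}\leq1$.
\end{lemma}

\pf Summing over images shows that the scalar Green function of $Y_\theta$ is at most $C(1+{\rm dist}^{-2})$. For a section $\xi$ of $\Lambda^-\otimes\ad P$ with $\Vert\xi\Vert_*<\infty$, let $u=\lim_{\kappa\downarrow0}(\nabla^*\nabla+\kappa)^{-1}\xi$. By Kato's inequality the heat kernel of $\nabla^*\nabla$ is dominated by the scalar one. So the limit exists and $|u|\leq C\Vert\xi\Vert_*$.

Integration by parts gives $\Vert\nabla u\Vert_{L^2}\leq C\Vert\xi\Vert_*$. Since $|F_A|\leq1$, interior estimates in local Coulomb gauges give $|\nabla u|\leq C\Vert\xi\Vert_*$. As $\Lambda^-$ is flat, the equation $F^-_{A+2\dd_A^*u}=0$ reads
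\[\xi=-F_A^-+F_A^-\#u+\nabla u\#\nabla u,\]
where $\#$ denotes fixed bilinear maps. The right hand side is a contraction of a small ball in the norm $\Vert\cdot\Vert_*$. The solution is smooth by elliptic regularity. \epf

\begin{theorem}\label{screw}
If $\theta/2\pi$ is rational, every instanton over $Y_\theta$ has $F=\cO(r^{-2})$. If $\theta/2\pi$ is irrational, then for every positive function $h(R)\to0$ there is an ${\rm SU}(2)$ instanton over $Y_\theta$, of arbitrarily small energy, with
\[\limsup_{R\to\infty}\frac1{h(R)}\int_{r>R}|F|^2=\infty .\]
\end{theorem}

\pf In the rational case $\R^3\times S^1$ is a finite cover, and Lemma \ref{decay} applies. Assume that $\theta/2\pi$ is irrational. We glue infinitely many light monopoles along the axis.

{\it The building blocks.} For every charge $l\geq1$ and mass $\mu>0$ there is an SU$(2)$ monopole on $\R^3$ which is symmetric around the $x_3$-axis \cite{pr,don}. Its Higgs field $\Phi$ has eigenvalues tending to $\pm i\mu$. By \cite[Chapter IV]{jt}, its curvature is $O(r^{-2})$ and $\nabla(\Phi/|\Phi|)$ decays exponentially. So outside a ball it is the sum of a connection on the eigenbundles $L\oplus L^{-1}$ and an exponentially small off-diagonal form $b$.

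The rotations lift to an action of $\R$ on the bundle which preserves the monopole. Hence the monopole, centered anywhere on the axis, descends to an instanton over $Y_\theta$. By scaling, its curvature tends to zero in $L^2\cap L^\infty$ as $\mu\to0$ with $l$ fixed.

Along the axis the lifted action has constant weights $\pm j$. The weights of $L$ on the two half-axes differ by $\deg L=\pm l$, so they are $l/2$ and $-l/2$ in some order. Therefore the holonomy of $L$ around the circle over a point of the axis tends to
\begin{equation}\label{axis}
\exp2\pi i(\mu\pm l\alpha)\qquad\mbox{as }x_3\to\pm\infty .
\end{equation}
Here $\alpha$ is $\theta/4\pi$ up to a sign which does not depend on $l$ or $\mu$.

{\it The parameters.} Fix a small $\varepsilon>0$. Starting from $l_1=1$, choose $l_{n+1}\geq1$ so that the fractional part $\delta_n>0$ of $-(l_n+l_{n+1})\alpha$ is very small in terms of $\varepsilon$, $n$ and $l_1,\dots,l_n$. This is possible because $\alpha$ is irrational. Put $\mu_n=\sum_{j\geq n}\delta_j$. We can thus arrange that the monopole $A_n$ of charge $l_n$ and mass $\mu_n$ has curvature at most $2^{-n}\varepsilon$ in $L^2$ and in $L^\infty$.

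Let $E_n=\Vert F_{A_n}\Vert^2_{L^2(Y_\theta)}$. Choose $\rho_n\geq1/(\varepsilon E_n)$ so large that $\Vert b_n\Vert_*\leq2^{-n}\varepsilon$ outside radius $\rho_n$, and that at least half of the energy lies within radius $\rho_n/2$. Center $A_n$ at $(0,0,D_n)$, and let $B_n\subset Y_\theta$ be the region within radius $\rho_n$ of that point. The $D_n$ are chosen last and inductively, each as large as we please. In particular the regions $4B_n$ are disjoint.

{\it The approximate solution.} Let $L_n'$ be $L_n$ twisted by the flat line bundle of holonomy $\exp2\pi i(l_n\alpha-\mu_n)$. By (\ref{axis}), $L_n'$ converges smoothly to the trivial connection on any fixed region $r\leq R$ as $D_n\to\infty$. Let $L_0$ be flat with holonomy $\exp2\pi i(\mu_1-l_1\alpha)$. For rapidly increasing $D_n$ the product $L=L_0\otimes\bigotimes_nL_n'$ then converges smoothly on $Y_\theta\setminus\bigcup B_n$.

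The bundle $L\otimes L_n^{-1}$ extends over $4B_n$, with curvature as small as we please. By (\ref{axis}), its holonomy at the axis is as close as we please to $\exp2\pi i$ of
\[\mu_1-l_1\alpha+l_n\alpha-\mu_n+\sum_{j<n}2l_j\alpha=\sum_{j<n}\big(\delta_j+(l_j+l_{j+1})\alpha\big)\in\Z .\]
So it has a trivialization over $4B_n$ whose connection form $a_n$ satisfies $\Vert a_n\Vert_*+\Vert\dd a_n\Vert_*\leq2^{-n}\varepsilon$.

Define $A$ to be $A_n$ on $B_n$. Cut off $b_n$ by a function $\chi$ on $2B_n\setminus B_n$, switch on $a_n$ on $3B_n\setminus2B_n$, and use $L\oplus L^{-1}$ elsewhere. On $2B_n\setminus B_n$ we have
\[F_A^-=\left(\dd\chi\wedge b_n+(\chi^2-1)b_n\wedge b_n\right)^-,\]
while the anti-self-dual curvature of $L_j\oplus L_j^{-1}$ is $-(b_j\wedge b_j)^-$. Summing over $n$,
\[\Vert F^-_A\Vert_*+\Vert F_A\Vert_{L^2}+\Vert F_A\Vert_{L^\infty}\leq C\varepsilon .\]

{\it The exact solution.} Let $F'$ be the curvature of the connection $A+a$ given by Lemma \ref{taubes}. We have
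\[\tr(F'\wedge F'-F_A\wedge F_A)=\dd\,\tr\big(a\wedge(F_A+F')-\tfrac13a\wedge a\wedge a\big).\]
So for every compactly supported $0\leq\zeta\leq1$,
\[\Big|\int\zeta^2|F'|^2-\int\zeta^2\left(|F_A^+|^2-|F_A^-|^2\right)\Big|\leq C\Vert\dd\zeta\Vert_{L^\infty}\left(1+\Vert\zeta F'\Vert_{L^2}\right).\]
Letting $\zeta\to1$ gives $\Vert F'\Vert_{L^2}\leq C\varepsilon$. Next take $\zeta$ supported in $B_n$ and equal to 1 on $\frac12B_n$. This gives
\[\int_{B_n}|F'|^2\geq\tfrac12E_n-C/\rho_n\geq\tfrac14E_n .\]
It remains to choose $D_n$ so large that $h(D_n-\rho_n)\leq E_n/n$. \epf

\begin{remark}\rm
Thus Theorem \ref{asym} cannot be extended to all the ends allowed in \cite{bg}. We have not constructed such solutions over the curved Kerr or Chen--Teo spaces, and Theorem \ref{index} does not cover these spaces. Nor do we determine in general which $\cM(P,\Gamma)$ are non-empty.
\end{remark}

\section{Appendix}\label{five}

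Here we prove Theorem \ref{index}. All indices are taken at the weight $\delta=-1$. Write $D_V$ for $\dd^*\oplus\sqrt2\,\dd^-$ with coefficients in a bundle $V$, and $D_1$ for the untwisted operator.

For $D_1$ there is no critical degree in $(-2,0)$, so its kernel and cokernel consist of $L^2$ harmonic forms. By \cite[Corollaries 1 and 3]{hhm} and invariance under quasi-isometries, the spaces of $L^2$ harmonic forms of degrees $0$, $1$ and $2$ are $0$, $H^1(X,\R)$ and $H^2(X,\R)$, and the $L^2$ signature is that of $X$. Hence
\begin{equation}\label{triv}
\ind D_1=b^1(X)-b^-(X).
\end{equation}

Consider a coupled Dirac operator on an ALF space which near infinity, after passing to the cyclic cover, is asymptotic to a sum of operators $\cD_c$. Assume that $c\neq0$ on each summand with $\lambda\in\Z$ and $q\neq0$. Then $-1$ is not critical, so the operator is Fredholm. Define its {\it defect} $\partial$ to be its index minus the integral of its Atiyah--Singer form.

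The defect is additive. It is unchanged if we deform the metric and connection near infinity to the exact model, or vary $c$ within the allowed range. Indeed, the operators stay Fredholm, and the integrals are constant by the observation preceding (\ref{ch}).

The defect also depends only on the operator near infinity. By conformal covariance, the index at $\delta=-1$ is the $L^2$ index for the complete metric $r^{-2}g$. The relative index theorem \cite{gl,bb} says that if two $L^2$-Fredholm Dirac operators on complete manifolds agree outside compact sets, then their indices differ by the difference of the Atiyah--Singer integrals over these sets. So we may compute defects on any convenient filling of the end.

Let $Z$ be obtained from $[0,\infty)\times N_k$ by collapsing the circles at $r=0$. Give it the metric
\[\dd r^2+v(r)^2g_{S^2}+w(r)^2\eta^2 .\]
Here $w$ is concave, $w=\sin r$ for $r\leq\pi/3$, and $w=1$ for $r\geq2$. Also $v(r)=R\,v_1(r/R)$ with $R\geq4$, where $v_1\geq1$ is a fixed smooth function equal to 1 on $[0,\frac12]$ and to the identity on $[2,\infty)$.

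\begin{lemma}\label{cap}
If $(\lambda,q)$ is normalized as in (\ref{norm}), then the defect of $\cD_q$ on $L(\lambda,m)$ exceeds that of the untwisted Dirac operator by
\[(\lambda-\tfrac12)q-\tfrac k2\lambda(1-\lambda).\]
\end{lemma}

\pf By (\ref{norm}) we may deform $c$ from $q$ to a large positive value if $\lambda<1$, and to a large negative value if $\lambda=1$. Put $\lambda'=\lambda+c/2v$ and $\kappa=\min(\lambda',1-\lambda')$. For $R$ large in terms of $c$ and $\lambda$ we have $\kappa\geq|c|/2v$. Couple the Dirac operator of $Z\setminus\{r=0\}$ to
\[\nabla_m+i\ell\eta,\qquad\ell=\tfrac12w'+(1-w')\lambda' .\]
In the $T$-invariant spin frame, $\nabla_T=\partial_T+i(\ell\pm\frac12w')+O(w^2v^{-2})$. The term $\frac12w'$ in $\ell$ turns the two half-spin bundles of the plane fibers into the trivial bundle and the vertical tangent bundle. The form $(1-w')\eta$ is smooth. So the operator extends over $r=0$ as a ${\rm spin}^c$ Dirac operator $\cD$ on $Z$.

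Let $K=-w''/w\geq0$. The scalar curvature is $2K+O(v^{-2})$, and the twisting curvature acts with norm at most $|\frac12-\lambda'|K+C(1+|c|)v^{-2}$. Both numbers $\ell\pm\frac12w'$ have distance at least $(1-w')\kappa$ from $\Z$. The Lichnerowicz formula and Fourier expansion along the circles therefore give, for compactly supported spinors of either chirality,
\[\Vert\cD\psi\Vert^2\geq\int\Big(\kappa K+\tfrac12\kappa^2(1-w')^2-\frac{C(1+|c|)}{v^2}\Big)|\psi|^2\geq\Big(\frac{c^2}{32}-C(1+|c|)\Big)\Vert\psi/v\Vert^2 .\]
We used $K+(1-w')^2\geq\frac14$. The constant $C$ does not depend on $c$ or $R$.

If $\psi\in W^1_{-1}$ and $\cD\psi=0$, the inequality applies by density to $v^{1/2}\psi$. Since $|\cD(v^{1/2}\psi)|\leq Cv^{-1/2}|\psi|$, it forces $\psi=0$ once $|c|$ is large. The weight $-1$ is its own dual, so the index is zero. By (\ref{ch}),
\[\partial=\int_{1/2}^\lambda(m-k\ell)\,\dd\ell+\frac1{24}\int_Zp_1=(\lambda-\tfrac12)q+\tfrac k2(\lambda-\tfrac12)^2+\frac1{24}\int_Zp_1 .\]
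Subtracting the case $\lambda=q=0$, computed with the same $R$, proves the lemma. \epf

\noindent{\it Proof of Theorem \ref{index}.} Let $V=\ad P\otimes\C$, and write $\partial(V)$ for the defect of $D_V$. The Atiyah--Singer form of $D_V$ is $2\ch_2(V)$ plus $d$ times that of $D_1$. Hence
\begin{equation}\label{diff}
\ind D_A=2e_\ad+d\,\ind D_1+\partial(V)-d\,\partial(1).
\end{equation}
Over a cyclic end each summand of $V$ contributes two Dirac operators. So Lemma \ref{cap} gives $\partial(V)-d\,\partial(1)=\beta(\Gamma)$, and (\ref{triv}) finishes this case.

Suppose that the end is dihedral. The involution extends to a free isometry of $Z$; let $p:Z\to Z'$ be the quotient. The compactification of $Z$ is an $S^2$-bundle over $S^2$, so $\ind D_1=-1$ on $Z$ by (\ref{triv}). The compactification of $Z'$ has Euler characteristic 2 and $b^1=0$, hence $b^2=0$. So on $Z'$ we have $\ind D_1=0$ and $\ind D_\epsilon=-1$. Pushing an operator forward from $Z$ to $Z'$ preserves its defect. Writing $\tilde\partial$ for defects over the cyclic cover, we obtain
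\begin{equation}\label{eps}
\partial(\epsilon)=\partial(1)-1,\qquad\tilde\partial(1)=2\partial(1)-1 .
\end{equation}

Near infinity write $V=V_0\oplus V_1$, where $V_0$ is the part with $\lambda\in\Z$ and $q=0$. This part is flat and pulled back from $\R P^2$, so it consists of $n_+$ trivial bundles and $n_-$ copies of $\epsilon$. Let $d_1=d-n_+-n_-$ be the rank of $V_1$.

The involution sends the eigenbundle with parameters $(\lambda,q)$ to the one with $(-\lambda,-q)$. The sum of two distinct such eigenbundles is a push-forward, and is therefore isomorphic, with its connection, to its twist by $\epsilon$. The only other part of $V_1$ has $(\lambda,q)=(\frac12,0)$, and all its modes are massive. The complex bundle $\epsilon\oplus\epsilon$ is topologically trivial over $\R P^2$, so over the end its connection differs from the trivial one by $\cO(r^{-1})$. By (\ref{massive}), such a change does not affect the defect of a massive part.

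Thus, without changing the defect, we may replace four copies of $V_1$ by two copies of $V_1\oplus(V_1\otimes\epsilon)=p_*p^*V_1$. The resulting operator extends over $Z'$, by pushing forward the operators of Lemma \ref{cap}. The cyclic case and (\ref{eps}) now give
\begin{align*}
\partial(V)&=n_+\partial(1)+n_-\partial(\epsilon)+\tfrac12\big(\beta(\Gamma)+d_1\tilde\partial(1)\big)\\
&=d\,\partial(1)+\tfrac12\beta(\Gamma)-\tfrac12(d-n_++n_-).
\end{align*}
Inserting this into (\ref{diff}) completes the proof. $\Diamond$

\end{document}
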